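\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{example}[definition]{Example}
\newenvironment{proof}{{\it Proof.}}{\hfill $\square$ \vskip 4mm}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\begin{document}
\title{From State Sums to Fusion Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the invariants of closed oriented 3-manifolds given by finite state sums with nonnegative weights on vertices and edges. If such a sum is independent of the triangulation, it is a finite sum of Turaev--Viro invariants of spherical fusion categories. No local identity between the weights is assumed. The conclusion also holds for arbitrary complex weights when the model is locally invariant. In dimension four we show that no finite state sum, over any field, distinguishes homeomorphic closed oriented smooth manifolds.
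\end{abstract}

\section*{Introduction}

A state sum is computed by labeling the simplices of a triangulated manifold with elements of a finite set, multiplying one weight for each simplex, and adding over all labelings. When the answer is independent of the triangulation one has a topological lattice field theory. The basic problem is to find all of them. In dimension two they come from semisimple algebras \cite{bp}, \cite{fhk}. In dimension three there are constructions from 3-cocycles \cite{dw}, Hopf algebras \cite{ku}, \cite{cfs}, $6j$-symbols \cite{tv} and, more generally, spherical fusion categories \cite{bw}. The 3-algebras of Lawrence \cite{rl}, and the strong 3-algebras and $\Delta$-groups of Staic \cite{st}, were introduced in the search for the structure that plays the role of the semisimple algebra.

Earlier classification results start from exact local equations. Chung, Fukuma and Shapere \cite{cfs} identified the solutions of one ansatz with a class of Hopf algebras. A more general ansatz is an orbifold datum in vector spaces \cite{crs}, which consists of a separable algebra, a module and tensors subject to eight identities. For simple data the resulting theory is that of a Drinfeld center, by Carqueville, Mulevi\v cius, Runkel, Schaumann and Scherl \cite{cmrss} and Mulevi\v cius \cite{mu}. Bauer, Eisert and Wille \cite{bew1}, \cite{bew2} compare such ansatzes diagrammatically and argue that they have topological boundaries. For fully extended theories, the relation between boundaries and fusion categories is a theorem of Freed and Teleman \cite{ft}.

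In this paper we start from the invariant itself. We allow any finite sets of labels, nonnegative weights on vertices and edges, and arbitrary complex weights on triangles and tetrahedra. We assume only that the number $Z(M)$ obtained from a closed oriented 3-manifold does not depend on the triangulation. Theorem \ref{main} says that there are spherical fusion categories $\cC_1,\dots,\cC_r$, with positive dimensions, such that
$$Z(M)=TV_{\cC_1}(M)+\dots+TV_{\cC_r}(M)$$
for all connected $M$. Every such sum occurs. The proof also applies to locally invariant models with arbitrary complex weights, and these give exactly the sums over all spherical fusion categories. This second statement is the expected one, and is closer to the work just cited.

The difficulty is that the weights may violate the identities attached to Pachner moves. We show that the errors are nilpotent in a suitable sense, and we remove them by two iterations which stop after finitely many steps. The first produces a semisimple algebra on the edges, and the second a solution of the pentagon equation. The correction terms are modeled on the contracting homotopies for separable algebras and for Ocneanu rigidity \cite[Section 7]{eno}. Lifting monoidal structures through a radical is a theme of Andr\'e and Kahn \cite{ank}. What is new here is the topological reason why the iterations stop.

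The last section concerns dimension four, where one motivation for constructing state sums has been to detect smooth structures \cite{cf}, \cite{cks}. Reutter \cite{re} proved that semisimple oriented field theories cannot do so. We prove this for every finite state sum over every field, with no assumption of semisimplicity, positivity or local invariance (Theorem \ref{four}). In both dimensions we use the replica trick of physics, which expresses the trace of a power through a cyclic branched cover; see \cite{dgp} for its use in topological field theory.

\section{Preliminaries}

We begin with the definition of a lattice model and the results we need from the literature. Manifolds are compact, oriented and piecewise linear, and homeomorphisms preserve the orientation. A triangulation is a simplicial complex with ordered vertices. A $\Delta$-complex is obtained from ordered simplices by order preserving identifications of faces. For tensor categories we follow \cite{egno}.

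\begin{definition}
An $n$-dimensional lattice model over a field $k$ consists of finite sets $L_0,\dots,L_n$ and weights $\omega_0,\dots,\omega_{n-1},\omega_n^+,\omega_n^-$. A state of a complex assigns an element of $L_j$ to each $j$-simplex, and the weight of index $j$ is a $k$-valued function on the states of the standard $j$-simplex, faces included. For a triangulated closed $n$-manifold $K$ put
$$Z(K)=\sum_{\text{states }\ell}\ \prod_{\sigma\in K}\omega_{\dim\sigma}(\ell|_\sigma).$$
On an $n$-simplex one uses $\omega_n^+$ or $\omega_n^-$, according to whether its order agrees with the orientation. The model is topological if $Z(K)$ depends only on the PL homeomorphism type of $K$.
\end{definition}

Until Section \ref{secfour} we take $n=3$ and $k=\mathbb C$.

\begin{definition}
A model is positive if $\omega_0$ and $\omega_1$ take values in $[0,\infty)$. It is locally invariant if, for every triangulated ball with a fixed state on its boundary, the sum over all extensions of the product of the interior weights depends only on the boundary and its state.
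\end{definition}

Local invariance is what one usually proves by checking Pachner moves. It does not follow from the invariance of $Z$.

\begin{example}
Label each triangle by a flux $-1$, $0$ or $1$ through it. Give a tetrahedron weight $1$ if its four fluxes vanish or if its total outward flux is positive, and weight $0$ otherwise. All other weights are $1$. On a closed manifold the outward fluxes add up to zero, so only the zero state contributes and $Z=1$. A tetrahedron with outward fluxes $(1,1,-1,0)$ has weight $1$, but after the $1$--$4$ move the corresponding sum is $0$.
\end{example}

\begin{example}\label{tvex} \cite{bw}, \cite[Chapter 13]{tvi}
Let $\cC$ be a spherical fusion category with associator $F$. Write a closed manifold $M$ as a $\Delta$-complex with $v$ vertices, and color its edges by simple objects. A triangle carries the space $\Hom(c_{02},c_{01}\otimes c_{12})$. A positive tetrahedron carries the corresponding block of $F/\dim c_{13}$, and a negative one that of $F^{-1}/\dim c_{02}$. If $\langle c\rangle$ is the contraction of these tensors, the Turaev--Viro invariant is
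\begin{equation}\label{tvform}
TV_\cC(M)=(\dim\cC)^{-v}\sum_c\ \langle c\rangle\prod_e\dim c_e .
\end{equation}
After a choice of bases this is a locally invariant topological model. One has $TV_\cC(S^1\times S^2)=1$ and $TV_\cC(M\#N)=\dim\cC\cdot TV_\cC(M)\,TV_\cC(N)$.
\end{example}

We shall use three more facts.
\begin{itemize}
\item Every closed connected oriented 3-manifold is a $\Delta$-complex with one vertex. This is dual to the existence of a branched standard spine \cite{bep}.
\item In a fusion category over $\mathbb C$ the functor $x\mapsto x^{****}$ is monoidally isomorphic to the identity \cite[Theorem 2.6]{eno}.
\item In a semigroup of nilpotent operators on a space of dimension $N$, every product of $N$ elements is zero. This is Levitzki's theorem \cite[Chapter 2]{rr}.
\end{itemize}

\section{Gluing Systems}

A ball with given boundary has many triangulations, and they may give different tensors. In this section we work with all of these tensors and their affine combinations at once.

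A {\it face} is a copy of one of three oriented polygons with directed sides: the triangle with sides $01$, $12$, $02$, the bigon whose two sides go from $0$ to $1$, and the monogon. By a {\it surface} we mean an oriented surface obtained from finitely many faces by identifying pairs of sides, respecting directions. A face of a surface is positive if the two orientations agree, and negative otherwise. A {\it decomposition} of a 3-manifold presents it as a quotient of finitely many balls, the {\it pieces}. The boundary of each piece is a surface, and some positive faces are identified with negative faces of the same kind. The pieces need not be embedded.

Fix finite sets $I_0$ and $I_1$ of colors for vertices and edges, with nonzero weights $w:I_0\to\mathbb C$ and $d:I_1\to\mathbb C$. Each edge color prescribes the colors of the two ends of the edge. For each kind of face $f$ and each coloring $c$ of its boundary, fix a finite dimensional space $H_f(c)$. For a surface $\Sigma$ put
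$$H(\Sigma)=\bigoplus_c\ \bigotimes_f H_f(c)^{\pm},$$
where $c$ runs over the colorings of $\Sigma$ and negative faces get the dual space.

Suppose that each piece $B$ of a decomposition of $M$ carries an element of $H(\partial B)$. The {\it contraction} is the element of $H(\partial M)$ obtained by pairing the spaces of identified faces and summing over the colors of the interior vertices and edges, with their weights.

\begin{definition}
A gluing system for an invariant $Z$ consists of the above data and a nonempty affine subspace $\cB(S)\subset H(S)$ for every 2-sphere $S$, compatible with isomorphisms of spheres. We require that, whenever each piece $B$ of a decomposition of $M$ carries an element of $\cB(\partial B)$:

{\rm (i)} if $M$ is a ball, the contraction lies in $\cB(\partial M)$;

{\rm (ii)} if $M$ is closed, the contraction equals $Z(M)$.

\noindent The system is positive if $w$ and $d$ are positive, and exact if every $\cB(S)$ is a point.
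\end{definition}

\begin{proposition}\label{model}
A topological model gives a gluing system for its invariant. The system is positive if the model is positive, and exact if the model is locally invariant.
\end{proposition}
\begin{proof}
Make each kind of face a $\Delta$-complex by coning its boundary. The second barycentric subdivision of a $\Delta$-complex is simplicial. We order its vertices by the dimensions of the simplices of the first subdivision which they represent. Vertices of equal rank are not adjacent, so ties do not matter.

Let $I_0$ be the set of vertex labels of nonzero weight, and $w=\omega_0$. Let $I_1$ be the set of states of the twice subdivided edge in which all weights are nonzero, and let $d$ be the product of the weights in the open edge. A basis of $H_f(c)$ is the set of states of the twice subdivided face which extend $c$.

Consider a $\Delta$-complex structure on the ball which extends the one on $S$, for instance the cone. For a state of the subdivided boundary, sum over its extensions the product of the weights of the simplices interior to the ball or to a positive face. This defines an element of $H(S)$. Let $\cB(S)$ be the affine hull of all these elements. A contraction of such elements is the corresponding sum for the glued $\Delta$-complex, since each weight is counted once. So (i) and (ii) hold for them, and by multilinearity for their affine combinations. The last assertion follows from the definitions.
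\end{proof}

From now on every system is either positive or exact. An {\it error} is a difference of two elements of some $\cB(S)$. Pieces will carry elements of $\cB$ or errors. If at least one piece carries an error, then by multilinearity the contraction is an error when $M$ is a ball, and is zero when $M$ is closed.

Suppose that $\partial W=\overline\Sigma\cup\Sigma'$, where the two surfaces meet along their common boundary. An element of $H(\partial W)$ is a linear map $H(\Sigma)\to H(\Sigma')$ which preserves the coloring of $\partial\Sigma$. We multiply it by the weights of the interior vertices and edges of $\Sigma'$, and call the result its {\it operator}. With this convention gluing corresponds to composition.

\begin{lemma}\label{nil}
Let $W$ be a decomposed manifold with $\partial W=\overline\Sigma\cup\Sigma$, in which some piece carries an error. Then its operator $T$ is nilpotent.
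\end{lemma}
\begin{proof}
In an exact system $T=0$. In a positive system, glue $n\geq2$ copies of $W$ in a cycle. The result is a closed manifold, so
$$\sum_c \rho(c)\tr(T_c^n)=0 .$$
Here $c$ runs over the colorings of $\partial\Sigma$, $T_c$ is the corresponding block of $T$, and $\rho(c)>0$ is the product of the weights on $\partial\Sigma$. The sequences $(\lambda^n)_{n\ge2}$ with $\lambda\neq0$ are linearly independent. A nonzero eigenvalue of $T$ would occur in this sum with a positive coefficient, so there is none.
\end{proof}

For discs $D$, $D'$ with the same boundary, let $P(D,D')$ be the affine space of operators of elements of $\cB(\overline D\cup D')$. We call them {\it pillows}. They are closed under composition. A disc $D$ is {\it good} if $id\in P(D,D)$.

\begin{proposition}\label{good}
{\rm (a)} If $D$ is good, every element of $P(D,D)$ is unipotent. If $D'$ is also good, every element of $P(D,D')$ has an inverse in $P(D',D)$.

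{\rm (b)} After replacing each $H_f(c)$ by a direct summand, we may assume that every face is good.
\end{proposition}
\begin{proof}
(a) For $g\in P(D,D)$, the operator $g-id$ is nilpotent by Lemma \ref{nil}. For $g\in P(D,D')$ choose any $h\in P(D',D)$. Both $gh$ and $hg$ are unipotent. Hence $g^{-1}=\sum_{j\geq0}(id-hg)^jh$, which is an affine combination of pillows.

(b) Take $p\in P(f,f)$. Since $p^2-p$ is nilpotent, there is a polynomial $q$ with $q(0)=0$ and $q(1)=1$ such that $\pi_f=q(p)$ is idempotent. It lies in $P(f,f)$. Attaching a pillow to a face of a ball gives a ball, so $\bigotimes\pi_f$ maps $\cB(S)$ into itself. Replace $H_f$ by the image of $\pi_f$, and $\cB(S)$ by the set of its elements fixed by $\bigotimes\pi_f$. Conditions (i) and (ii) are inherited.
\end{proof}

We shall need nilpotence also for balls nested inside each other. Let $B'$ be an embedded piece of a decomposed ball $B$, and suppose that $K=B'\cap\partial B$ is a graph without isolated vertices. Glue the other pieces along their common faces and call the result $W$.

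Then $W$ is a manifold. Indeed, the link in $B$ of a vertex of $K$ is a disc. Its link in $B'$ is a subdisc which meets the boundary in a finite nonempty set, so what remains is cut into discs. The link of any other vertex of $B'$ is a sphere from which a disc is removed. The boundary of $W$ consists of $\partial B$ and $\partial B'$, both cut open along $K$. In particular:
\begin{equation}\label{path}
\text{if $K$ is a path, then $W$ is a ball.}
\end{equation}
For in this case $\partial W$ is a sphere and the interior of $W$ lies in $B$, so Alexander's theorem applies.

\begin{definition}
A shell over a sphere $S$ is a decomposed ball $B$ with boundary $S$, together with an embedded piece $B'$ whose boundary is also identified with $S$. We require that $B'\cap\partial B$ is a union of vertices and edges, and that one of the other pieces carries an error. Putting an arbitrary vector on $B'$ and contracting gives an endomorphism of $H(S)$.

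The pattern of the shell is the partially defined injection, on the vertices and edges of $S$, which sends a cell of $\partial B'$ to the cell of $\partial B$ with which it coincides.
\end{definition}

Substituting one shell for the piece $B'$ of another composes their endomorphisms and their patterns. The periodic cells of a pattern form a subgraph of $S$.

\begin{proposition}\label{shell}
Consider a family of shells over $S$. Suppose that for every composite of their patterns, the graph of periodic cells has no isolated vertex. Then every product of $\dim H(S)$ of their endomorphisms is zero.
\end{proposition}
\begin{proof}
By Levitzki's theorem it is enough to show that each composite shell is nilpotent. After passing to a power, its pattern is the identity on the periodic graph $K$ and is undefined elsewhere. Let $\Sigma$ be $S$ cut open along $K$. The manifold $W$ above has boundary $\overline\Sigma\cup\Sigma$, so its operator $T$ is nilpotent by Lemma \ref{nil}.

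The space $H(S)$ is the sum of those blocks of $H(\Sigma)$ in which all copies of each cell of $K$ have the same color. The endomorphism of the shell is the restriction of $T$ to these blocks, up to conjugation by the weights of the interior cells of $\Sigma$.
\end{proof}

\begin{remark}
An isolated vertex in $K$ would acquire a torus as its link when $W$ is closed up. We know nothing about the state sum of such a singular space. The two iterations below are arranged so that this case never occurs.
\end{remark}

\section{Reduced Systems}

The aim of this section is to change the edge colors so that good discs can be glued along an edge. The new colors will be the simple modules of an algebra.

Let $e_1$ and $e_2$ be edges of spheres $S_1$ and $S_2$, with $e_2$ not a loop. Cut the spheres along these edges, and glue the left side of each cut to the right side of the other. We get a sphere $S$ with two new edges. For $x_j\in H(S_j)$ define $x_1*x_2\in H(S)$ as follows. Its component is $x_1\otimes x_2/d_i$ when both new edges have color $i$, and is zero when their colors differ.

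\begin{definition}
A gluing system is reduced if every face is good and $\cB(S_1)*\cB(S_2)\subset\cB(S)$ for all $S_1,S_2,e_1,e_2$ as above.
\end{definition}

Apply this condition to the doubles of two discs. It shows that in a reduced system, two good discs glued along one boundary edge, which is not a loop in the second disc, form a good disc.

Start with any system in which the faces are good. Let $A=\bigoplus A_{pq}$ be the space of the bigon, where $p$ and $q$ are the colors of its left and right sides. The suspension of a polygon is a ball. Its boundary has two vertices, an edge for each corner of the polygon, and a bigon for each side.

Consider the suspended triangle with two negative bigons and one positive bigon. An element of $\cB$ for this ball is a product $A_{pq}\otimes A_{qr}\to A_{pr}$. We extend it by zero to $A\otimes A$ and call it an {\it admissible} product. We also fix an element $u^0\in\bigoplus A_{pq}\otimes A_{qp}$ of $\cB$ for the suspended 2-gon with two positive bigons. Multiplying its $(p,q)$ component by $d_q$ gives an element $u=\sum u_1\otimes u_2$.

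\begin{proposition}\label{assoc}
There is an associative admissible product.
\end{proposition}
\begin{proof}
Take any admissible product, and put
$$\alpha(a,b,c)=(ab)c-a(bc),\qquad \gamma(a,b)=\sum\alpha(a,b,u_1)u_2 .$$
The associator $\alpha$ is an error on the suspended quadrilateral. We number the four edges $0,1,2,3$, so that $0$ is the left side of $a$. The map $\gamma$ is the contraction of a suspended triangle with one interior edge, whose weight is included in $u$. So $\gamma$ is an error, and $ab-\gamma(a,b)$ is again admissible. Let $\alpha'$ be its associator.

Every bilinear product satisfies
$$\alpha(ab,c,x)-\alpha(a,bc,x)+\alpha(a,b,cx)=a\,\alpha(b,c,x)+\alpha(a,b,c)\,x .$$
Put $x=u_1$ and multiply by $u_2$ on the right. Substituting the result into the expansion of $\alpha'$ gives
\begin{align*}
\alpha'(a,b,c)={}&\Big[\alpha(a,b,c)-\sum(\alpha(a,b,c)u_1)u_2\Big]\\
&+\Big[\sum\alpha(a,b,cu_1)u_2-\sum(\alpha(a,b,u_1)u_2)c\Big]\\
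&-\sum\alpha(a,\alpha(b,c,u_1),u_2)+\gamma(\gamma(a,b),c)-\gamma(a,\gamma(b,c)).
\end{align*}
Attach identity pillows to the four outer bigons. Each of the five terms is then a shell applied to $\alpha$. In the first, $\alpha$ is followed by a difference of two pillows. In the second, the complement of $\alpha$ is a suspended quadrilateral filled in two ways, and the difference is an error. In the last three we take for $B'$ the outer occurrence of $\alpha$, and the inner occurrence is the error.

In every case the pattern fixes the edge $0$ and the two vertices, which are the ends of this edge. The same is true for composites, so Proposition \ref{shell} applies. After finitely many repetitions of the correction the associator is zero.
\end{proof}

Fix such a product. We now argue as in dimension two \cite{fhk}. Let $L_a$ be left multiplication by $a$, and put
$$\tau(a)=\sum_q d_q\tr\Big(L_a\Big|\bigoplus_pA_{pq}\Big).$$
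The form $\tau(a_1\cdots a_n)$ is the contraction of $n$ suspended triangles arranged around an interior edge. So it belongs to $\cB$ for the suspended $n$-gon with negative bigons. Therefore $\theta(a)=\sum\tau(au^0_1)u^0_2$ is a pillow on the bigon. It is invertible by Proposition \ref{good}, and so the form $\tau(ab)$ is nondegenerate.

A nilpotent ideal lies in the kernel of this form. Hence $A$ is semisimple, and in particular it has a unit. The grading comes from orthogonal idempotents $1_p\in A_{pp}$. Thus
$$A=\bigoplus_i\End(U_i),\qquad U_i=\bigoplus_pU_{ip},\qquad A_{pq}=\bigoplus_iU_{ip}\otimes U_{iq}^*,$$
and
\begin{equation}\label{newd}
\tau=\sum_id'_i\tr_{U_i},\qquad d'_i=\sum_pd_p\dim U_{ip}\neq0 .
\end{equation}
The inverse of the form $\tau(ab)$ is $\Omega=\sum u^0_1\otimes\theta^{-1}(u^0_2)$, so it belongs to $\cB$. In terms of matrix units,
$$\Omega=\sum_i\frac1{d'_i}\sum_{\mu,\nu}e^i_{\mu\nu}\otimes e^i_{\nu\mu}.$$

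\begin{proposition}\label{reduce}
If $Z$ has a positive (respectively exact) gluing system, then it has a positive (respectively exact) reduced system.
\end{proposition}
\begin{proof}
Keep the vertex colors. The new edge colors are the indices $i$, with weights $d'_i$. All colors $p$ with $U_{ip}\ne0$ have the same ends, and we take these as the ends of $i$. Put
$$H'_f(c')=\bigoplus_cH_f(c)\otimes\bigotimes_{\text{sides }s}U^{\pm}_{c'(s)c(s)},$$
where the dual is taken when $f$ lies to the right of $s$.

For a sphere $S$, let $S^+$ be obtained by opening each edge into a positive bigon. Split the space $\bigoplus_iU_{ip}\otimes U_{iq}^*$ of each new bigon between the two adjacent faces. Also multiply by the old weights of the sides of the positive faces of $S$. This gives an isomorphism $\iota:H(S^+)\to H'(S)$. Define $\cB'(S)=\iota\,\cB(S^+)$.

Given a decomposition of $M$, carve out a thin spindle around each edge, pinched at the two ends of the edge. A piece with boundary $S$ becomes a piece with boundary $S^+$. If $n$ wedges of pieces meet at the edge, the spindle is a suspended $n$-gon for an interior edge, and a suspended $(n+1)$-gon for a boundary edge. We obtain a new decomposition of $M$, with boundary $(\partial M)^+$. Put $\tau(a_1\cdots a_n)$ on the interior spindles and the product $a_1\cdots a_n$ on the others.

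The interior vertices have not changed. The interior edges are now the sides of the identified faces, and their weights are the factors included in $\iota$. Multiplication of matrices pairs the spaces $U^{\pm}$ across the identified faces, and $\tau$ supplies the weight $d'_i$. So the old contraction of the new decomposition equals the new contraction of the old decomposition. This proves (i) and (ii) for $\cB'$.

Next take $x_j\in\cB(S_j^+)$ for $j=1,2$. Join the two balls, at the bigons of $e_1$ and $e_2$, by the suspended quadrilateral
$$a\otimes a'\mapsto\sum a\Omega_1\otimes a'\Omega_2 .$$
The result is a ball with boundary $S^+$. This map sends $e^i_{\mu\nu}\otimes e^j_{\mu'\nu'}$ to $\delta_{ij}\,e^i_{\mu\nu'}\otimes e^i_{\mu'\nu}/d'_i$. Hence $\iota$ takes the contraction to $\iota x_1*\iota x_2$, which therefore lies in $\cB'(S)$.

Finally apply Proposition \ref{good}(b), which preserves this property. Positivity is preserved by (\ref{newd}), and exactness by the definition of $\cB'$.
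\end{proof}

\section{The Pentagon Equation}

In this section we associate a multifusion category to a reduced system.

Let $\cC$ be the semisimple category whose simple objects are the edge colors. Define a bilinear functor $\otimes$ by taking for $\Hom(k,i\otimes j)$ the space of the triangle with colors $i,j,k$ on the sides $01,12,02$. This space is zero if the ends do not match. We often write $xy$ for $x\otimes y$.

A bracketing $t$ of $x_1\cdots x_n$, with $n\geq2$, is a triangulation of the polygon with vertices $0,\dots,n$. It is a good disc. The elements of $P(t,t')$ are natural isomorphisms from $t$ to $t'$. If we substitute a product for a variable, or tensor with a new variable, we again get a pillow: place the given pillow between two identity pillows of the larger polygon.

Consider a pillow from $t\otimes z$ to $t'\otimes z$. Its two triangles $(0,n,n+1)$ have two edges in common. Folding one onto the other gives a ball with boundary $\overline t\cup t'$, in which the vertex $n+1$ is interior. Thus we have a linear operation $E$ on natural transformations which maps $P(t\otimes z,t'\otimes z)$ to $P(t,t')$. On the summand where the side $0n$ has color $m$ it is
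$$E(f)=\sum_{z,l}w(z)\,\frac{d_zd_l}{d_m}\,\tr_{\Hom(l,mz)}f_{mm}.$$
Here $w(z)$ is the weight of the final vertex of $z$, and $f_{mm}$ is the block of $f$ in which both diagonals $0n$ have color $m$. The operation $E$ commutes with substitution in the variables $x_j$, and
$$E\big((g\otimes z)f(h\otimes z)\big)=g\,E(f)\,h .$$
The pillow $E(id)$ is diagonal and unipotent, so it is the identity. In other words
\begin{equation}\label{bubble}
\sum_{z,l}w(z)\,d_zd_l\dim\Hom(l,mz)=d_m
\end{equation}
for every $m$ which occurs in a product.

\begin{proposition}\label{pent}
There is an $F\in P((x_1x_2)x_3,\,x_1(x_2x_3))$ which satisfies the pentagon equation.
\end{proposition}
\begin{proof}
For a natural transformation $G:(x_1x_2)x_3\to x_1(x_2x_3)$ write
$$G_0=x_1\otimes G(x_2,x_3,x_4),\qquad G_1=G(x_1x_2,x_3,x_4),\qquad G_2=G(x_1,x_2x_3,x_4),$$
$$G_3=G(x_1,x_2,x_3x_4),\qquad G_4=G(x_1,x_2,x_3)\otimes x_4 .$$
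The index is the vertex of the pentagon which is omitted. Take any pillow $F$, and put
$$\Phi=(F_0F_2)^{-1}F_3F_1,\qquad \beta=\Phi-F_4 .$$
Then $\beta$ is an error on a sphere $S$ made of two triangulated pentagons. The pentagon equation says that $\beta=0$. Define a new pillow
$$F'=E(\Phi)=F+E\beta,$$
and let $\beta'$ be its error. We shall express $\beta'$ through shells applied to $\beta$.

For each bracketing $t$ define $\kappa_t(z):t\otimes z\to x_1(x_2(\cdots(x_nz)))$ by induction. For a single letter it is the identity. If $t$ involves $x_1,\dots,x_k$ and $t'$ involves $x_{k+1},\dots,x_n$, then
$$\kappa_{tt'}(z)=\kappa_t\big(x_{k+1}(\cdots(x_nz))\big)\circ\big(t\otimes\kappa_{t'}(z)\big)\circ F(t,t',z).$$
For each side $F_i:t\to t'$ of the pentagon write $\kappa_{t'}^{-1}\kappa_t=F_i\otimes z+b_i$. The definition of $\kappa$ and the naturality of $F$ give
\begin{align*}
b_0&=F(x_1,x_2(x_3x_4),z)^{-1}\,\big(x_1\otimes\beta(x_2,x_3,x_4,z)\big)\,F(x_1,(x_2x_3)x_4,z),\\
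b_1&=\beta(x_1x_2,x_3,x_4,z),\quad b_2=\beta(x_1,x_2x_3,x_4,z),\quad b_3=\beta(x_1,x_2,x_3x_4,z),\\
b_4&=F(x_1(x_2x_3),x_4,z)^{-1}\,\beta(x_1,x_2,x_3,x_4z)\,F((x_1x_2)x_3,x_4,z).
\end{align*}
The maps $\kappa_{t'}^{-1}\kappa_t$ form a commutative pentagon, because the products telescope:
\begin{equation}\label{tele}
(F_3\otimes z+b_3)(F_1\otimes z+b_1)-(F_0\otimes z+b_0)(F_2\otimes z+b_2)(F_4\otimes z+b_4)=0 .
\end{equation}
Apply $E$ to (\ref{tele}) and subtract the result from $F'_3F'_1-F'_0F'_2F'_4=F'_0F'_2\beta'$. The terms without $\beta$ cancel. For $i=1,2,3$ we have $E(b_i)=(E\beta)_i$, so the linear terms with these indices cancel too. We are left with
\begin{equation}\label{newerr}
F'_0F'_2\,\beta'=\big(E(b_0)-(E\beta)_0\big)F_2F_4+F_0F_2\big(E(b_4)-(E\beta)_4\big)+R .
\end{equation}
Here $R$ is a signed sum of terms such as $E(b_3b_1)$ and $(E\beta)_3(E\beta)_1$, each of which contains $\beta$ with at least two different indices.

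Multiply (\ref{newerr}) by the pillow $(F'_0F'_2)^{-1}$ and regard its terms as decomposed balls. We insert identity pillows above and below before each folding, and again at the end. Then every occurrence of $\beta$ is an embedded piece whose faces and diagonals are interior. Its position depends only on its index $i$, and is described by the following pattern $\varphi_i$:
$$\varphi_i(j)=j\ \ (j<i),\qquad \varphi_i(j)=j+1\ \ (i\leq j\leq3),\qquad \varphi_i(4)\ \text{undefined}.$$
A side $(j,j+1)$ with $j\leq2$ and $j+1\neq i$ goes to the side joining the images of its ends. On all other edges $\varphi_i$ is undefined.

In each term of $R$ choose for $B'$ an occurrence of $\beta$ with index $i\ne1$. Another occurrence supplies the error, so the term is a shell applied to $\beta$.

Now let $i=0$ or $4$. In both $E(b_i)$ and $(E\beta)_i$, the piece $\beta$ meets the boundary in the same path of three edges. By (\ref{path}) the two complements are balls, and they have the same boundary. So their difference is an error, which we put on a single piece. Hence the first two terms of (\ref{newerr}) also give shells applied to $\beta$.

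Thus $\beta'$ is a linear combination of shells applied to $\beta$, with patterns $\varphi_0,\varphi_2,\varphi_3,\varphi_4$. Consider a composite of these patterns, and let $r$ be the smallest index in it. The vertices $j<r$ and the sides between them are fixed. Every other vertex is increased or lost. So the periodic graph is empty if $r=0$, and is a path with $r-1$ edges if $r\geq2$. Since $r\neq1$, Proposition \ref{shell} applies. After finitely many repetitions of $F\mapsto F'$ we have $\beta=0$.
\end{proof}

Fix such an $F$. A color which occurs on no triangle with nonzero space does not contribute to any contraction of tetrahedra. We delete these colors from $\cC$.

\begin{proposition}\label{multi}
$\cC$ is zero or a multifusion category.
\end{proposition}
\begin{proof}
We first find the unit. Let $D$ be a good disc with the boundary of a bigon, and let $H(D)_{ij}$ be the summand with boundary colors $i,j$. Identifying the two sides of $D$ gives a sphere $S_1$. The double of $D$ is obtained from $S_1$ and $\overline{S_1}$ by the operation of the previous section. So $P(D,D)$ contains the operator of an element $x_1*x_2$, which has rank at most $\delta_{ij}$ on $H(D)_{ij}$. This operator is invertible. Hence $\dim H(D)_{ij}=\nu_i\delta_{ij}$ with $\nu_i\in\{0,1\}$. By Proposition \ref{good} the numbers $\nu_i$ do not depend on $D$.

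Attach a monogon to the side $01$ or to the side $12$ of a triangle. Both results are such discs $D$. If $\one$ is the object whose multiplicity spaces are those of the monogon, we get $\one\otimes i\cong i^{\oplus\nu_i}\cong i\otimes\one$.

Attaching $D$ to a side of a triangle gives a good disc with the boundary of a triangle. Comparing dimensions, we see that $\nu_i=1$ for every color which was not deleted. So $\one\otimes-$ and $-\otimes\one$ are equivalences, and $\one\otimes\one\cong\one$. This makes $\cC$ a monoidal category \cite[Definition 2.1.1]{egno}. From now on we suppress the associator.

Color the edges $01,12,23,02,13,03$ of a tetrahedron by $x,y,z,m,n,l$. The tetrahedron which carries $F^{-1}$ is also a pillow from the square $012\cup123$ to the square $013\cup023$. Both squares are good, so this pillow is invertible. Up to the factor $d_l/d_m$ on the summand $l$ of the target, it is the map
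\begin{equation}\label{theta}
\bigoplus_y\Hom(n,yz)\otimes\Hom(xy,m)\to\Hom(xn,mz),\qquad \eta\otimes\varepsilon\mapsto(\varepsilon\otimes z)(x\otimes\eta).
\end{equation}
By additivity (\ref{theta}) is bijective also for $m=n=\one$. Take $z=x$. We obtain a simple object $y$ and maps $\eta:\one\to yx$ and $\varepsilon:xy\to\one$ with $(\varepsilon\otimes x)(x\otimes\eta)=id_x$. The scalar $\zeta=(y\otimes\varepsilon)(\eta\otimes y)$ satisfies $\varepsilon(x\otimes\zeta)=\varepsilon$, so $\zeta=1$. Thus $x=y^*$. By uniqueness of duals the map $x\mapsto y$ is injective on the finite set of simple objects, hence bijective. So every simple object has both duals.
\end{proof}

\section{$Z=TV_{\cC_1}+\dots+TV_{\cC_r}$}

It remains to recognize the edge weights as quantum dimensions, and to compare the two state sums.

Write $\one=\bigoplus_s\one_s$ with $\one_s$ simple, and $\cC_{st}=\one_s\otimes\cC\otimes\one_t$. Let $d_s$ be the weight of the color $\one_s$, and $w_s$ the weight of its vertex. For simple $y\in\cC_{ss}$ put $\delta_y=d_y/d_s$. Let $\Tr$ be the trace on endomorphisms in $\cC$ determined by $\Tr(id_l)=d_l$ for simple $l$.

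\begin{proposition}\label{sph}
The fusion category $\cC_{ss}$ has a spherical structure in which $\dim y=\delta_y$.
\end{proposition}
\begin{proof}
Glue the tetrahedra $F^{-1}$ and $F$ along the faces $013$ and $023$. This gives a pillow $\Lambda$ on the good square $012\cup123$, so $\Lambda$ is unipotent. Take simple objects $y\in\cC_{ss}$ and $z\in\cC_{st}$, and give the boundary of the square the colors $x=y^*$, $m=\one_s$, $z$ and $n$. The diagonal must then have color $y$, and $\Hom(y^*y,\one_s)$ is spanned by the evaluation $\varepsilon$. So $\Lambda$ acts on $\Hom(n,yz)$. As $n$ varies we get a unipotent automorphism $\Lambda_{y,z}$ of $yz$.

Let $\varepsilon':\one_s\to y^*y$ satisfy $\varepsilon\varepsilon'=id$. The tensors of the two tetrahedra are $F^{-1}/d_m$ and $F/d_n$. The interior edge contributes $d_l$, and the diagonal of the target contributes $d_y$. So for $\eta:n\to yz$ and $\xi:yz\to n$, formula (\ref{theta}) shows that the scalar $\xi\Lambda_{y,z}\eta$ equals
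$$\frac{d_y}{d_sd_n}\Tr\big((\varepsilon\otimes z)(y^*\otimes\eta\xi)(\varepsilon'\otimes z)\big).$$
The maps $\eta\xi$ span $\End(yz)$. Hence for every $f\in\End(yz)$,
\begin{equation}\label{lens}
\Tr(\Lambda_{y,z}f)=\delta_y\Tr\big((\varepsilon\otimes z)(y^*\otimes f)(\varepsilon'\otimes z)\big).
\end{equation}

For simple $y\in\cC_{ss}$ define an isomorphism $\psi_y:y^{**}\to y$ by $(y^*\otimes\psi_y)\,{\rm coev}_{y^*}=\delta_y\varepsilon'$. Extend it to a natural isomorphism on $\cC_{ss}$. The categorical trace
$$g\mapsto{\rm ev}_x\,(x^*\otimes g\psi_x)\,{\rm coev}_{x^*}$$
equals $\Tr(g)/d_s$, since this is true for simple $x$.

Now let $z\in\cC_{ss}$. The right side of (\ref{lens}) is $d_s$ times the categorical trace of $f$ computed with $\psi_y\otimes\psi_z$ in place of $\psi_{yz}$. So it equals $\Tr(f(\psi_y\otimes\psi_z)\psi_{yz}^{-1})$. Since $\Tr$ is nondegenerate,
$$\Lambda_{y,z}=(\psi_y\otimes\psi_z)\,\psi_{yz}^{-1}.$$
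By naturality, the same expression formed with the isomorphisms $\psi_y\psi_{y^{**}}:y^{****}\to y$ equals $\Lambda_{y,z}^2$. By \cite[Theorem 2.6]{eno}, these isomorphisms differ from a monoidal one by a scalar on each simple object. So $\Lambda_{y,z}^2$ acts by a scalar on each $\Hom(n,yz)$. As $\Lambda_{y,z}$ is unipotent, it is the identity. Thus $\psi$ is a pivotal structure with dimensions $\delta_y$.

It remains to show that $\delta_y=\delta_{y^*}$. Equation (\ref{bubble}) for $m=\one_s$ reads
$$\sum_tw_t\sum_{z\in\cC_{st}}d_z^2=d_s\ne0 .$$
So there is a $t$ for which $Q=\sum_{z\in\cC_{st}}d_z^2$ is not zero. Put $N_{yz}^n=\dim\Hom(n,yz)$. Taking $f=id$ in (\ref{lens}) and using unipotence, we get $\sum_nN_{yz}^nd_n=\delta_yd_z$ for $z\in\cC_{st}$. Since $N_{yz}^n=N_{y^*n}^z$,
$$\delta_yQ=\sum_{z,n\in\cC_{st}}N_{yz}^nd_nd_z=\delta_{y^*}Q .$$
Therefore the structure is spherical.
\end{proof}

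We are now in a position to prove the classification.

\begin{theorem}\label{main}
Let $Z$ be the invariant of a topological 3-dimensional lattice model over $\mathbb C$. Suppose that the model is positive, or that it is locally invariant. Then there are spherical fusion categories $\cC_1,\dots,\cC_r$, with $r\geq0$, such that
$$Z(M)=TV_{\cC_1}(M)+\dots+TV_{\cC_r}(M)$$
for every closed connected oriented 3-manifold $M$. If the model is positive, all simple objects of the $\cC_j$ have positive dimension.

Conversely, every such sum is the invariant of a locally invariant model, which is positive when the dimensions are positive.
\end{theorem}
\begin{proof}
By Propositions \ref{model} and \ref{reduce} there is a reduced system for $Z$. Let $\cC$ be its category. Write $M$ as a $\Delta$-complex with one vertex. Put $F/d_{c_{13}}$ on the positive tetrahedra and $F^{-1}/d_{c_{02}}$ on the negative ones. These are elements of $\cB$, so the contraction is $Z(M)$.

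If an edge has a color in $\cC_{st}$, mark its initial end by $s$ and its final end by $t$. In a triangle with nonzero space, the two ends which meet at a corner have the same mark. The link of the vertex is connected. So in every coloring which contributes, all colors lie in one category $\cC_{ss}$.

Substitute $d_y=d_s\dim y$. Since $\chi(M)=0$, the number of edges exceeds the number of tetrahedra by one. Comparing with (\ref{tvform}), we find
$$Z(M)=\sum_sw_sd_s\dim\cC_{ss}\cdot TV_{\cC_{ss}}(M).$$
The coefficients do not depend on $M$. Collecting equal invariants, we write $Z=\sum_ja_jTV_{\cC_j}$ with $a_j\in\mathbb C$ and the $TV_{\cC_j}$ distinct. We claim that the $a_j$ are nonnegative integers.

Let $S$ be the boundary of a tetrahedron. The connected decomposed cobordisms $W$ from $S$ to $S$, with pieces carrying elements of $\cB$, form a semigroup. Their operators $T_W$ give a representation of it on $H(S)$. Let $\widehat W$ be $W$ with its boundary capped by two balls. Every closed connected manifold arises in this way, and
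$$\tr T_W=Z(\widehat W\#S^1\times S^2)=\sum_ja_j\chi_j(W),\qquad \chi_j(W)=\dim\cC_j\cdot TV_{\cC_j}(\widehat W).$$
By Example \ref{tvex} each $\chi_j$ is a nonzero one-dimensional representation. It takes the value $\dim\cC_j$ when $\widehat W=S^1\times S^2$, so it determines $TV_{\cC_j}$. Thus the $\chi_j$ are distinct. The characters of the nonzero irreducible representations of a semigroup are linearly independent. Hence $a_j$ is the multiplicity of $\chi_j$ in a composition series of $H(S)$, which proves the claim. We repeat $\cC_j$ exactly $a_j$ times. In a positive system the numbers $\delta_y$ are positive.

For the converse, take the disjoint union of the label sets of the models in Example \ref{tvex}. Give weight zero to every simplex on which labels from different models occur.
\end{proof}

\begin{corollary}
If $\omega_0$ and $\omega_1$ are positive constants in a topological model, the $\cC_j$ can be taken to be representation categories of semisimple quasi-Hopf algebras.
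\end{corollary}
\begin{proof}
The weight $d$ in Proposition \ref{model} is constant. By (\ref{newd}) the dimensions $\delta_y$ are rational. Being positive, they are the Frobenius--Perron dimensions, hence integers. A fusion category with integer Frobenius--Perron dimensions is the representation category of a semisimple quasi-Hopf algebra \cite[Theorem 8.33]{eno}.
\end{proof}

\begin{corollary}
There are infinitely many pairs of non-homeomorphic closed 3-manifolds which are not distinguished by any topological model that is positive or locally invariant.
\end{corollary}
\begin{proof}
Funar \cite{fu} found infinitely many pairs of torus bundles with non-isomorphic fundamental groups on which $TV_\cC$ agrees for every spherical fusion category $\cC$.
\end{proof}

\begin{remark}
Positivity enters the construction only through Lemma \ref{nil}. We do not know whether Theorem \ref{main} holds for topological models which are neither positive nor locally invariant. Models whose weights depend on the whole star of a vertex, as in \cite{bew2}, are also not covered.
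\end{remark}

\section{State sums for 4-manifolds}\label{secfour}

In this section $k$ is any field and the weights are arbitrary. Recall that in dimension four the smooth and PL classifications agree. Two closed connected 4-manifolds are {\it stably diffeomorphic} if they become diffeomorphic after connected sum with $N$ copies of $S^2\times S^2$, for some $N$.

Take an unknotted and untwisted annulus in $S^3$, and push its interior into the 4-ball. The double of the region it sweeps out is a solid torus $\Sigma\subset S^4$. Let $Y_n$ be the $n$-fold cyclic cover of $S^4$ branched along $\partial\Sigma$. It is the double of the corresponding cover of the 4-ball. By \cite{ak} the latter is a ball with $n-1$ handles of index two, and its intersection form vanishes because the Seifert form of the annulus does. The double of such a handlebody is a connected sum of copies of $S^2\times S^2$ \cite[Corollary 5.1.6]{gs}. So
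\begin{equation}\label{cover}
Y_n\cong\#^{\,n-1}(S^2\times S^2).
\end{equation}

\begin{theorem}\label{four}
Let $Z$ be the invariant of a topological 4-dimensional lattice model over a field $k$. If $M$ and $M'$ are stably diffeomorphic, then $Z(M)=Z(M')$.
\end{theorem}
\begin{proof}
We may assume that $k$ is algebraically closed. Choose a ball in $S^4$ which contains $\Sigma$ in its interior, and embed this ball in $M$ and in $M'$. Triangulate both manifolds so that they induce the same triangulation of $\Sigma$. Pass to the second barycentric subdivisions, ordered as in Proposition \ref{model}. Then all the complexes below are simplicial.

Cut $M$ and $M'$ open along $\Sigma$. Each of the resulting manifolds is bounded by two copies of $\Sigma$ which meet along $\partial\Sigma$. Sum over the interior states, including the weights of the simplices interior to one copy of $\Sigma$. We get operators $T$ and $T'$ on the vector space spanned by the states of $\Sigma$. They preserve the state $c$ of $\partial\Sigma$. Let $\rho$ be the operator which multiplies by the product $\rho(c)$ of the weights on $\partial\Sigma$.

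Choose $M_1,\dots,M_n\in\{M,M'\}$, with corresponding operators $T_1,\dots,T_n$, and glue the cut manifolds in a cycle. Each $M_j$ is the connected sum of $S^4$ and $M_j$, formed away from $\Sigma$. Therefore
$$\tr(\rho\,T_1\cdots T_n)=Z(M_1\#\cdots\#M_n\#Y_n).$$
For $n>N$, formula (\ref{cover}) allows us to replace $M$ by $M'$ in one place at a time. So the right side is the same for all $2^n$ choices. Taking the alternating sum gives
$$\tr\big(\rho\,(T-T')^n\big)=0\qquad(n>N).$$
On the block $c$ the operator $\rho$ is a scalar. Hence there are $a_\lambda\in k$ such that
$$\tr\big(\rho\,(T-T')^n\big)=\sum_\lambda a_\lambda\lambda^n\qquad(n\geq1),$$
where $\lambda$ runs over the distinct nonzero eigenvalues of $T-T'$. By the Vandermonde determinant all $a_\lambda$ vanish. The case $n=1$ now gives $Z(M)-Z(M')=0$.
\end{proof}

\begin{corollary}
No topological 4-dimensional lattice model, over any field, distinguishes two closed oriented smooth 4-manifolds related by an orientation preserving homeomorphism.
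\end{corollary}
\begin{proof}
The invariant is multiplicative under disjoint union, so we may assume that the manifolds are connected. Then they are stably diffeomorphic by a theorem of Gompf \cite{go}.
\end{proof}

\begin{remark}
Orientability matters here. H\"ohn \cite{ho} has given a state sum, defined also for nonorientable manifolds, which separates a homeomorphic pair of them.
\end{remark}

\end{document}
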